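\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{euscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{On unitary representability of dual groups of Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{43A35, 22A10, 46B28, 46B09}
\keywords{Unitarily representable, dual group, positive definite,
compact approximation property, Schwartz space}

\begin{document}
\begin{abstract}
Let $\widehat E=(E^*,\tau_k(E))$ be the dual group of a Banach space
$E$. Galindo proved that $\widehat E$ embeds in a power of $\ell_1$,
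and is therefore unitarily representable, when $E$ is an
$\mathscr L_\infty$-space. We characterize the Banach spaces that
satisfy each of these two conclusions. The first holds exactly when
$E^*$ embeds in an $L_1$-space. The second implies that $E^*$ is
unitarily representable in its norm topology, and is equivalent to this
if $E$ has the bounded compact approximation property.

The equivalence fails in general. We construct a subspace $E$ of $c_0$
such that $E^*$ is unitarily representable and $\widehat E$ is not. A
change of one parameter gives unitarily representable dual groups that
embed in no power of $\ell_p$, $0<p\le2$.
\end{abstract}
\maketitle

\section{Introduction}
A topological group is \emph{unitarily representable} if it is
topologically isomorphic to a group of unitary operators on a Hilbert
space, with the strong operator topology. This paper studies that
property for the dual group $\widehat E$ of a Banach space $E$, that is,
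for $E^*$ with the topology $\tau_k=\tau_k(E)$ of uniform convergence on
compact subsets of $E$.

Norm topologies are well understood. By work of Aharoni, Maurey and
Mityagin \cite{amm}, Megrelishvili \cite{megr} and Nikishin
\cite{niki}, a Banach space is unitarily representable if and only if it
embeds linearly in some $L_0(\mu)$, or equivalently in some $L_p(\mu)$
with $0<p<1$; see \cite[Chapter 8]{bl}. For dual groups the basic result
is due to Galindo \cite[Theorem 3.3]{gali}. Using a covering theorem from
\cite{fjps}, he showed that $\widehat E$ embeds in a power of $\ell_1$
whenever $E$ is an $\mathscr L_\infty$-space. He also showed that
$\widehat{\ell_1}$ is not unitarily representable. His application to
free locally convex spaces over compact spaces was extended to all
Tychonoff spaces by Uspenski\u\i\ \cite{uspe}.

These results lead one to compare three properties of a Banach space
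$E$:
\begin{itemize}
\item[(A)] $\widehat E$ embeds in a power of $\ell_1$;
\item[(B)] $\widehat E$ is unitarily representable;
\item[(C)] the Banach space $E^*$ is unitarily representable.
\end{itemize}
In Section \ref{s3} we prove that (A) holds if and only if $E^*$ embeds
in an $L_1$-space. We then give a necessary and sufficient condition for
(B). It shows that (B) always implies (C), and that (C) implies (B) if
$E$ has the bounded compact approximation property. As an application,
the $C^*$-algebras that satisfy (B) are exactly the subhomogeneous ones.

No approximation hypothesis enters the description of (A), so the
natural conjecture is that (B) and (C) are always equivalent. Our main
result, Theorem \ref{main}, disproves it. In Sections \ref{s4} and
\ref{s5} we study subspaces $E_\lambda$ of $c_0$, $100\le\lambda\le200$.
All of them satisfy (C), none of their dual groups embeds in a power of
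$\ell_p$ with $0<p\le2$, and (B) holds precisely when $\lambda<200$.
Thus neither implication in (A)$\Rightarrow$(B)$\Rightarrow$(C) can be
reversed.

Approximation hypotheses are familiar in the theory of operators into
$L_0$. They appear in Mushtari's theorem on Sazonov topologies
\cite{mush} and in \cite[Theorem 4.5]{km}, where the approximating
operators have finite rank. The spaces with $\lambda<200$ show that an
obstruction to finite rank approximation does not decide our problem.
One has to exclude compact operators into $L_p$ as well, and this is
what happens at $\lambda=200$.

The construction borrows several ideas. Finite-dimensional spaces are
attached one after another, as in Pisier \cite{pis83}. The obstruction
is a quantity that is almost preserved from one level to the next, like
the traces of Enflo \cite{enfl} and Szankowski \cite{szan}. Random
variables whose mean is spread over many scales go back to Roberts'
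needle points \cite{robe}.

Some conventions are needed. Vector spaces are real, and complex ones
are regarded as real. Topologies are Hausdorff, and $B_X$ is the closed
unit ball of $X$. The symbol $E^*$ always refers to the norm topology. A
continuous homomorphism between topological vector spaces is linear, so
we need not distinguish group embeddings from linear ones. On bounded
subsets of $E^*$ the topology $\tau_k$ agrees with the weak$^*$
topology. By the Banach--Dieudonn\'e theorem, a map on $E^*$ is
$\tau_k$-continuous as soon as it is weak$^*$-continuous on bounded
sets.

\section{Positive definite functions and operators into $L_p$}\label{s2}
This section contains the known tools that we use. The first is the
standard criterion for unitary representability.

\begin{lemma}[see Lemma 2.1 of \cite{gali}]\label{pd}
An Abelian topological group is unitarily representable if and only if
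for every neighbourhood $U$ of $0$ there is a continuous real positive
definite function $\phi$ with $\phi(0)=1$ and $\phi\le1/2$ outside $U$.
\end{lemma}

Our negative definite functions are real-valued and vanish at $0$. They
are stable under sums, integrals and pointwise limits. If $\psi$ is
negative definite, then $e^{-\psi}$ is positive definite and
$\sqrt\psi$ is subadditive; in particular
$\psi(x+y)\le2\psi(x)+2\psi(y)$. Examples are $\|\cdot\|_p^p$ on $L_p$
for $0<p\le2$, and $1-\phi$ for $\phi$ as in Lemma \ref{pd}. See
\cite[Chapter 8]{bl} for all this.

The next lemma combines \cite[Lemma 4.2]{amm} with Nikishin's argument
\cite{niki}. We include the proof because we need it for locally convex
spaces.

\begin{lemma}\label{weak}
Let $X$ be a unitarily representable locally convex space, let $q_0$ be
a continuous seminorm on $X$, and let $0<p<1$. There are a continuous
seminorm $q$, a probability $\Pb$ and a linear map
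$T\colon X\to L_p(\Pb)$ such that
\[ q_0(x)\le\|Tx\|_p,\qquad \Pb(|Tx|>u)\le q(x)/u\qquad(x\in X,\ u>0).\]
In particular $T$ is continuous.
\end{lemma}
\begin{proof}
Take $\phi$ from Lemma \ref{pd} for $U=\{q_0<1\}$. The theorems of
Bochner and Kolmogorov give a linear map $T_0\colon X\to L_0(\Pb)$ with
$\phi(x)=\Ex e^{iT_0x}$. Since $\phi$ is continuous, there is a
continuous seminorm $q$ such that $\Pb(|T_0x|>1)\le1/16$ when
$q(x)\le1$.

Choose a maximal disjoint family of events $H_i$ of positive probability
for which there are $x_i$ with $q(x_i)\le1$ and $\Pb(H_i)|T_0x_i|>1$ on
$H_i$. Let $H$ be its union. A finite sum $x=\sum\pm\Pb(H_i)x_i$ has
$q(x)\le1$. At each point of the corresponding events, $|T_0x|>1$ for at
least half of the choices of signs. Hence $\Pb(H)\le1/8$. By maximality,
$T=1_{H^c}T_0$ satisfies $\Pb(|Tx|>u)\le q(x)/u$. If $q_0(x)\ge1$, then
\[ 1/2\le\Ex(1-\cos T_0x)\le1/4+2\|Tx\|_p^p .\]
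It remains to multiply $T$ and $q$ by $8^{1/p}$.
\end{proof}

We also need the following form of Nikishin's theorem.

\begin{theorem}[Nikishin \cite{niki}, see \cite{pis86}]\label{density}
Let $X$ be a Banach space and let $S\colon X\to\ell_p$ be bounded,
$0<p<1$. There are a constant $C$ and a probability $\Pb$ on
$\mathbb N$, charging every point, such that
$Tx(n)=\Pb(\{n\})^{-1/p}(Sx)_n$ satisfies $\Pb(|Tx|>u)\le C\|x\|/u$ for
all $x$ and all $u>0$.
\end{theorem}

\section{Dual groups of arbitrary Banach spaces}\label{s3}
Throughout this section $E$ is a Banach space and $F$ ranges over its
finite-dimensional subspaces. We fix an ultrafilter on the set of these
subspaces that refines the filter given by inclusion.

\begin{lemma}\label{unif}
Let $0<p\le1$. Suppose that every continuous seminorm on $\widehat E$ is
dominated by $\|T\cdot\|_p$ for some continuous linear map $T$ from
$\widehat E$ to an $L_p$-space. Then there are a constant $C$ and such
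maps $T_F$ with
\begin{equation}\label{local}
\|f|_F\|\le\|T_Ff\|_p\le C\|f\|\qquad(f\in E^*).
\end{equation}
\end{lemma}
\begin{proof}
Otherwise, for each $k$ some $F_k$ admits no such map with $C=k^2$. The
set $K=\bigcup_k k^{-1}B_{F_k}$ is compact. Take $T$ with
$\sup_K|f|\le\|Tf\|_p$. Then $kT$ satisfies \eqref{local} for $F_k$ with
$C=k\|T\|$, a contradiction for large $k$.
\end{proof}

The first theorem gives the exact range of the embedding in
\cite[Theorem 3.3]{gali}. Its proof is in the spirit of the classical
factorizations of compact operators, see \cite{figi}.

\begin{theorem}\label{l1}
The group $\widehat E$ embeds in a power of $\ell_1$ if and only if
$E^*$ is isomorphic to a subspace of some $L_1(\mu)$.
\end{theorem}
\begin{proof}
If $\widehat E$ embeds in a power of $\ell_1$, Lemma \ref{unif} applies
with $p=1$. Then $f\mapsto(T_Ff)_F$ embeds $E^*$ in an ultraproduct of
$L_1$-spaces, which is an $L_1$-space.

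Conversely, let $J\colon E^*\to L_1(\mu)$ satisfy
$\|f\|\le\|Jf\|_1\le C\|f\|$. We may assume that
$L_1(\mu)^*=L_\infty(\mu)$. Fix $F$ and a $\frac12$-net $x_1,\dots,x_m$
of its unit sphere. By the Hahn--Banach theorem,
$f(x_i)=\int g_i\,Jf\,d\mu$ with $\|g_i\|_\infty\le1$. Choose a finite
measurable partition $(H_k)$ and scalars $|c_{ik}|\le1$ with
$\|g_i-\sum_kc_{ik}1_{H_k}\|_\infty\le1/m$. Define $y_k\in E^{**}$ by
$y_k(f)=\int_{H_k}Jf\,d\mu$. Then
\[ \Bigl\|\sum_k\pm y_k\Bigr\|\le C,\qquad
\Bigl\|x_i-\sum_kc_{ik}y_k\Bigr\|\le C/m .\]
By local reflexivity there is an operator $u$ of norm at most $2$ from
the span of $F$ and the $y_k$ into $E$ that is the identity on $F$. Put
$v_i=x_i-\sum_kc_{ik}uy_k$, so that $\|v_i\|\le2C/m$. Let $T_Ff$ be the
finite sequence formed by the numbers $2f(uy_k)$ and $2f(v_i)$. This map
is weak$^*$-continuous, and
\[ \|f|_F\|\le2\max_i|f(x_i)|\le\|T_Ff\|_1\le8C\|f\| .\]

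A compact set $K\subset E$ lies in the closed absolutely convex hull of
a null sequence. After scaling, this sequence lies in $B_E$. Let $F_k$,
$k\ge0$, be the span of its terms with norm in $(2^{-k-1},2^{-k}]$. The
map $T=\bigoplus_k2^{-k}T_{F_k}$ takes values in $\ell_1$, is
weak$^*$-continuous on bounded sets, and satisfies
$\sup_K|f|\le\|Tf\|_1$. These maps define the topology $\tau_k$.
\end{proof}

\begin{theorem}\label{char}
Let $0<p<1$. The following conditions on $E$ are equivalent.
\begin{enumerate}
\item $\widehat E$ is unitarily representable.
\item There are a constant $C$ and continuous linear maps $T_F$ from
$\widehat E$ to $L_p$-spaces that satisfy \eqref{local}.
\item There is a family $\mathcal F$ of $\tau_k$-continuous negative
definite functions, equicontinuous at $0$ for the norm, with the
following property: for each weak$^*$-compact set $M$ disjoint from
$B_{E^*}$, some $\psi\in\mathcal F$ satisfies $\psi>1$ on $M$.
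\end{enumerate}
They imply that $E^*$ is unitarily representable.
\end{theorem}
\begin{proof}
The first condition implies the second by Lemmas \ref{weak} and
\ref{unif}. Assume the second. If $M$ is as in the third, compactness
gives $F$ with $\|f|_F\|>1$ on $M$. So the functions $\|T_F\cdot\|_p^p$
form a suitable family. Their limit $\psi$ along the ultrafilter is
negative definite and satisfies $\|f\|^p\le\psi(f)\le C^p\|f\|^p$. By
Lemma \ref{pd}, $E^*$ is unitarily representable.

Now assume the third condition, and let $U$ be a $\tau_k$-open
neighbourhood of $0$. After a dilation, $U\supset B_{E^*}$. Choose
$1=t_0<t_1<\cdots$ tending to infinity so that $\psi(f/t_k)\le2^{-k}$
whenever $\psi\in\mathcal F$ and $\|f\|\le k$. We select
$\psi_0,\psi_1,\ldots\in\mathcal F$ so that
\[ G_k=\{f\notin U\colon\psi_i(f/t_i)\le1\text{ for all }i<k\}\]
misses $t_kB_{E^*}$. This is true for $k=0$. If it is true for $k$, then
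$M=t_k^{-1}(G_k\cap t_{k+1}B_{E^*})$ is weak$^*$-compact and misses
$B_{E^*}$, and we take $\psi_k>1$ on $M$.

The series $\Psi=\sum_k\psi_k(\cdot/t_k)$ converges uniformly on bounded
sets, so $\Psi$ is $\tau_k$-continuous. Since $\bigcap_kG_k$ is empty,
$\Psi>1$ outside $U$. Lemma \ref{pd} applies with $\phi=e^{-\Psi}$.
\end{proof}

The space $E$ has the \emph{bounded compact approximation property} if
its identity is the pointwise limit of a bounded net of compact
operators. Every $\mathscr L_\infty$-space and every space with a basis
has this property.

\begin{corollary}\label{bcap}
If $E$ has the bounded compact approximation property, then $\widehat E$
is unitarily representable if and only if $E^*$ is.
\end{corollary}
\begin{proof}
Only sufficiency remains. Let $(S_\alpha)$ be a net as above, and take
$\phi$ from Lemma \ref{pd} for $U=B_{E^*}$. The functions
$3(1-\phi\circ S_\alpha^*)$ are negative definite, $\tau_k$-continuous
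and norm equicontinuous at $0$. Let $M$ be weak$^*$-compact and disjoint
from $B_{E^*}$. There are $x_1,\dots,x_m\in B_E$ with
$\inf_{f\in M}\max_i|f(x_i)|>1$. As $M$ is bounded, some $\alpha$
satisfies $\|S_\alpha^*f\|>1$ on $M$. Now apply Theorem \ref{char}.
\end{proof}

\begin{corollary}
The dual group of a $C^*$-algebra $\mathscr A$ is unitarily
representable if and only if the irreducible representations of
$\mathscr A$ have bounded finite dimension.
\end{corollary}
\begin{proof}
If the dimensions are bounded, $\mathscr A^{**}$ is a finite direct sum
of algebras $M_k(L_\infty(\mu_k))$. Then $\mathscr A^*$ is isomorphic to
an $L_1$-space and Theorem \ref{l1} applies. Otherwise $\mathscr A^*$
contains the trace classes of all finite dimensions isometrically, so
one of its ultrapowers contains the trace class of $\ell_2$. That space
is not unitarily representable, see \cite[p.~194]{bl} and
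\cite[Section 4]{gali}. By Lemma \ref{pd}, unitary representability of a
Banach space passes to its ultrapowers. Hence $\mathscr A^*$ is not
unitarily representable, and Theorem \ref{char} finishes the proof.
\end{proof}

\section{A family of subspaces of $c_0$}\label{s4}
We now define the spaces $E_\lambda$ and construct negative definite
functions on their duals. Fix $\lambda\in[100,200]$. Levels are indexed
by $j\ge j_0$, where $j_0$ is a sufficiently large absolute constant.
Put
\[ K_j=200^j,\quad d_j=j^4,\quad n_j=2^{j^2},\quad m_j=d_{j+1}n_j,\quad
r_j=\lceil8K_{j+1}/j^2\rceil .\]

The idea is as follows. Level $j$ has about $K_j$ dyadic scales. A
random functional of weak type $1$ can therefore have mass of order
$K_j$ there, but only $o(K_j)$ if it is $\tau_k$-continuous. The link
between consecutive levels forces this mass to grow by the factor
$\lambda$. The norm of each level is detected by a separate random
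functional, and blocks of dimension $d_j$ make the relative masses of
these functionals summable.

Finite sets carry their uniform probability. Integrals, norms
$\|\cdot\|_q$, the pairing $\langle f,\xi\rangle=\int f\xi$ and adjoints
all refer to it. We write $\delta_\omega$ for the function with
$\langle f,\delta_\omega\rangle=f(\omega)$.

Let $D_j=\{-1,1\}^{d_j}$. Let $\Theta_j$ be a set of size $n_j^{2r_j}$
carrying symmetric signs $\varepsilon_1,\dots,\varepsilon_{n_j}$, any
$2r_j$ of which are independent. For instance, take the polynomials of
degree less than $2r_j$ over the field with $n_j$ elements, and apply a
balanced sign function to their values.

Start with a set $\Omega_{j_0}$ of size $2^{16K_{j_0}}$. Suppose that
$\Omega_j$ is defined and that its size $N_j$ is a power of $2$. Affine
polynomials over the field with $N_j$ elements give a set $S_j$ of size
$N_j^2$ and $m_j$ pairwise independent, uniformly distributed maps
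\[ z_{a,l}\colon S_j\to\Omega_j\qquad(a\le d_{j+1},\ l\le n_j).\]
Put $\Omega_{j+1}=S_j\times\Theta_j\times D_j$. By induction,
\begin{equation}\label{size}
2^{16K_j}\le N_j\le2^{20K_j}.
\end{equation}

Let $I_j=\Omega_j\times\{1,\dots,d_j\}$, $W_j=\R^{I_j}$ and
$V_j=\R^{\Omega_j\times D_j}$. Define $R_j\colon W_j\to V_j$ and
$U_j\colon V_j\to W_{j+1}$ by
\begin{align*}
R_j\xi(z,g)&=\frac1{d_j}\sum_{b\le d_j}g_b\,\xi(z,b),\\
U_j\eta(s,\theta,g,a)&=\frac\lambda{n_j}\sum_{l\le n_j}
\varepsilon_l(\theta)\,\eta(z_{a,l}(s),g).
\end{align*}
Set $A_j=U_jR_j$ and $A_{j_0-1}=0$. Let $Q_{j+1}$ be the orthogonal
projection of $W_{j+1}$ onto the functions that are linear in the
variable $g\in D_j$, and let $Q_{j_0}$ be the identity. We have
$R_j^*\eta(z,b)=\int g_b\,\eta(z,g)\,dg$. Hence $d_jR_j^*R_j$ is the
identity, $d_jR_jR_j^*$ is the projection onto the functions linear in
$g$, and
\begin{equation}\label{comm}
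A_j(d_jR_j^*\eta)=Q_{j+1}U_j\eta\qquad(\eta\in V_j).
\end{equation}
The projection $Q_{j+1}$ is convolution in $g$ with $\sum_bg_b$, so its
norm on $L_1$ and on $L_\infty$ is at most $\sqrt{d_j}$. The
self-adjoint operator $P_j=j^{-4}(\mathrm{Id}-Q_j)$ therefore has norm
at most $j^{-2}$ on both spaces.

We use three norms on $W_j$:
\begin{gather*}
\|f\|_{(j)}=\int_{\Omega_j}\Bigl(\frac1{d_j}\sum_bf(z,b)^2\Bigr)^{1/2}dz,
\qquad |h|_j=2^{-K_j/2}\|h\|_2+\|P_jh\|_1,\\
[y]_j=\min\{\|f\|_{(j)}+|h|_j\colon y=f+h\}.
\end{gather*}
Note that $\|f\|_1\le\|f\|_{(j)}\le j^2\|f\|_1$. Dual norms are marked
with a star.

The space $E_\lambda$ consists of the sequences $\xi=(\xi_j)_{j\ge j_0}$,
$\xi_j\in W_j$, for which the numbers
\begin{equation}\label{normE}
\max\bigl\{\|\xi_j\|_{(j)}^*,\ |\xi_j-A_{j-1}\xi_{j-1}|_j^*\bigr\}
\end{equation}
tend to $0$. The norm of $\xi$ is their supremum. This is a closed
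subspace of a $c_0$-sum of finite-dimensional spaces, so it is
isomorphic to a subspace of $c_0$.

Let $X_0\subset E_\lambda^*$ be the space of finitely supported
sequences $x=(x_j)$, $x_j\in W_j$, acting by
$\sum_j\langle x_j,\xi_j\rangle$. We regard each $W_j$ as a subspace of
$X_0$. A \emph{decomposition} of $x\in X_0$ is a finitely supported
sequence of pairs $(f_j,h_j)$ with
\[ x_j=f_j+h_j-A_j^*h_{j+1}\quad\text{for all }j.\]
Its \emph{cost} is $\sum_j(\|f_j\|_{(j)}+|h_j|_j)$. For every sequence
$(\xi_j)$ we then have
\begin{equation}\label{pair}
\sum_j\langle x_j,\xi_j\rangle=\sum_j\bigl(\langle f_j,\xi_j\rangle+
\langle h_j,\xi_j-A_{j-1}\xi_{j-1}\rangle\bigr).
\end{equation}
By the Hahn--Banach theorem, the right side of \eqref{pair} exhibits
$E_\lambda^*$ as a quotient of the $\ell_1$-sum $\mathcal L$ of all
sequences of pairs of finite cost. In particular $X_0$ is dense in
$E_\lambda^*$.

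\begin{lemma}\label{flat}
For $w\in W_{j+1}$,
\[ \|A_j^*w\|_{(j)}\le\|U_j^*w\|_1\le
K_{j+1}^{-2}\bigl(\|w\|_1+2^{-K_{j+1}}\|w\|_2\bigr)
\le\tfrac18\bigl(\|w\|_{(j+1)}+|w|_{j+1}\bigr).\]
\end{lemma}
\begin{proof}
The first inequality follows from the formula for $R_j^*$, and the last
is clear. Write $r=r_j$ and $K=K_{j+1}$. Moments of order $2r$ of linear
combinations of the $\varepsilon_l$ are the same as for independent
signs. Khintchine's inequality thus gives
$\|U_j\eta\|_{2r}\le200\sqrt{2r/n_j}\,\|\eta\|_\infty$. By duality and
H\"older's inequality,
\begin{align*}
\|U_j^*w\|_1&\le200\sqrt{2r/n_j}\;\|w\|_1^{1-1/r}\|w\|_2^{1/r}\\
&\le200\sqrt{2r/n_j}\;2^{K/r}\bigl(\|w\|_1+2^{-K}\|w\|_2\bigr).
\end{align*}
Finally $2^{K/r}\le n_j^{1/8}$, and $200\sqrt{2r}\,n_j^{-3/8}\le K^{-2}$
for large $j$.
\end{proof}

\begin{lemma}\label{dual}
The norm of $E_\lambda^*$ has the following properties.
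\begin{itemize}
\item[(a)] For $x\in X_0$, $\|x\|$ is the infimum of the costs of its
decompositions.
\item[(b)] For $y\in W_j$, $[y]_j\le\|y\|\le\|y\|_{(j)}$.
\item[(c)] If $(f_j,h_j)$ is a decomposition of $x$ of cost $c$, then
$\|x\|\le\sum_j[f_j+h_j]_j+c/4$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that $\|\xi_j\|_{(j)}^*\le t$. By Lemma \ref{flat}, the
functional $A_j\xi_j$ is dominated by
$\frac t2(\|\cdot\|_{(j+1)}+|\cdot|_{j+1})$. The Hahn--Banach theorem
gives $\xi_{j+1}$ with $\|\xi_{j+1}\|^*_{(j+1)}\le t/2$ and
$|\xi_{j+1}-A_j\xi_j|^*_{j+1}\le t/2$. So every finite initial segment
on which \eqref{normE} is at most $1$ extends to an element of
$B_{E_\lambda}$.

(a) The infimum is a seminorm $c(\cdot)$ on $X_0$, and
$\|\cdot\|\le c(\cdot)$ by \eqref{pair}. Take a linear functional on
$X_0$ that is dominated by $c(\cdot)$ and equals $c(x)$ at $x$. It is
given by a sequence $(\xi_j)$ for which \eqref{normE} is always at most
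$1$. Keep an initial segment that covers the support of $x$, and extend
it as above.

(b) Choose $\xi_j$ with $\|\xi_j\|^*_{(j)}\le1$, $|\xi_j|_j^*\le1$ and
$\langle y,\xi_j\rangle=[y]_j$, and extend the segment
$(0,\dots,0,\xi_j)$. This gives the first inequality. The second is
clear.

(c) Let $f_j+h_j=f_j'+h_j'$ be a splitting that attains $[f_j+h_j]_j$,
and put $w_j=h_j'-h_j=f_j-f_j'$. Then
$\sum_j(\|w_j\|_{(j)}+|w_j|_j)\le2c$. The pairs
$(f_j'+A_j^*w_{j+1},h_j')$ form a decomposition of $x$, and Lemma
\ref{flat} bounds its cost as required.
\end{proof}

The next lemma embeds $(W_j,[\cdot]_j)$ in $L_1$ by means of functions
in $V_j$ with small mean modulus. The estimate for independent variables
in its proof is a special case of the Johnson--Schechtman inequality
\cite{js}.

\begin{lemma}\label{fresh}
There is a finitely supported measure $\mu_j$ of mass $2$ on $V_j$ such
that $\int|\eta(z,g)|\,d\mu_j(\eta)\le2j^{-2}$ for all $(z,g)$, and
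\[ \tfrac1{20}[y]_j\le\int|\langle y,d_jR_j^*\eta\rangle|\,d\mu_j(\eta)
\le2[y]_j\qquad(y\in W_j).\]
\end{lemma}
\begin{proof}
Let $m=2^{K_j}$. Take independent uniform points $(z_i,g^i)$, $i\le m$,
of $\Omega_j\times D_j$, and a uniform point $\omega$ of $I_j$. Let
$\mu_j$ be the sum of the laws of
\[ \eta'=\frac1{m\sqrt{d_j}}\sum_{i\le m}\delta_{(z_i,g^i)}
\qquad\text{and}\qquad\eta''=R_jP_j\delta_\omega .\]
We have $\Ex|\eta'(z,g)|=j^{-2}$. Since $P_j$ is self-adjoint,
$\Ex|\eta''(z,g)|\le\max_b\|P_j\delta_{(z,b)}\|_1\le j^{-2}$.

The integral in the statement equals $\Lambda(y)+\|P_jy\|_1$, where
\[ \Lambda(y)=\frac1{m\sqrt{d_j}}\,
\Ex\Bigl|\sum_{i,b}g^i_b\,y(z_i,b)\Bigr| .\]
Put $G(z)=(d_j^{-1}\sum_by(z,b)^2)^{1/2}$ and
$B=\Ex(\sum_iG(z_i)^2)^{1/2}$. Khintchine's inequality gives
\[ \frac B{\sqrt2\,m}\le\Lambda(y)\le\frac Bm\le
\min\{\|y\|_{(j)},\,m^{-1/2}\|y\|_2\},\]
and the upper estimate follows.

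For the lower one let $f=y1_{\{G>2B\}}$ and $h=y-f$. By Markov's
inequality, $\max_iG(z_i)\le2B$ with probability at least $1/2$.
Considering the events on which exactly one $G(z_i)$ exceeds $2B$, we
get $B\ge\frac m2\|f\|_{(j)}$. The variable
$Z=\sum_i(G^21_{\{G\le2B\}})(z_i)$ has mean $\sigma^2=m\|h\|_2^2$ and
variance at most $4B^2\sigma^2$. If $\sigma>8B$, then $Z\ge\sigma^2/2$
with probability at least $3/4$, which contradicts $\Ex\sqrt Z\le B$. So
$m^{-1/2}\|h\|_2\le8B/m$. Since
$\|P_jh\|_1\le\|P_jy\|_1+\|f\|_{(j)}$, we conclude that
\[ [y]_j\le12B/m+\|P_jy\|_1\le20\bigl(\Lambda(y)+\|P_jy\|_1\bigr).\qedhere\]
\end{proof}

Let $\chi(u)=1-e^{-u^2}$. This function is negative definite and
increases with $|u|$. It satisfies $\chi(u)\le\min(1,u^2)\le|u|$ and
$\chi(1)>1/2$. We shall often use the elementary estimates
\begin{equation}\label{dyadic}
\sum_{k\in\mathbb Z,\ 2^k<|u|}2^k\le2|u|,\qquad
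\sum_{k\in\mathbb Z,\ 2^k\ge|u|}2^{-k}u^2\le2|u| .
\end{equation}

\begin{lemma}\label{chain}
Put $\alpha_j=86j^{-2}$. For each $j$ there is a negative definite
function $\psi_j$ on $X_0$ that does not depend on the coordinates
$x_i$, $i<j$, is nondecreasing along rays from $0$, and has the
following properties.
\begin{itemize}
\item[(a)] If $y\in W_j$ and $[y]_j\le1$, then
$[y]_j/80-2^{-K_j}\le\psi_j(y)\le8[y]_j$.
\item[(b)] Let $J>j$. If $x$ has a decomposition of cost $c\le1$ with
$f_i=h_i=0$ for $i<J$, then
$\psi_j(x)\le14\,\alpha_j(\lambda/200)^{J-j}\sqrt c$.
\end{itemize}
\end{lemma}
\begin{proof}
We construct a Markov chain $(\xi_i,\eta_i)_{i\ge j}$, with
$\xi_i\in W_i$ and $\eta_i\in V_i$, on a space with a finite measure
$\nu$. The distribution of $\eta_j$ is
\[ \sum_{|k|\le21K_j}2^k\cdot
\bigl(\text{image of $\mu_j$ under }\eta\mapsto2^{-k}\eta\bigr),\]
and $\xi_j=d_jR_j^*\eta_j$. For $i>j$ put $\zeta_i=U_{i-1}\eta_{i-1}$.
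Conditionally on the past, take independent Poisson variables
$\Pi^i_{k,\omega}$, for $K_i<k\le2K_i$ and $\omega\in I_i$, with means
$2^k|\zeta_i(\omega)|/(K_i|I_i|)$. Set
\[ \xi_i=\sum_{k,\omega}\sgn\zeta_i(\omega)\,2^{-k}\,\Pi^i_{k,\omega}\,
\delta_\omega,\qquad\eta_i=R_i\xi_i .\]
Thus $\xi_i=d_iR_i^*\eta_i$ for all $i\ge j$. Define
\[ \psi_j(x)=\int\chi\Bigl(\sum_{i\ge j}\langle x_i,\xi_i\rangle\Bigr)d\nu .\]
Only (a) and (b) need proof.

(a) Write $u=\langle y,d_jR_j^*\eta\rangle$. Then
$\psi_j(y)=\int\sum_{|k|\le21K_j}2^k\chi(2^{-k}u)\,d\mu_j$. The sum is at
most $4|u|$ by \eqref{dyadic}. Since $\|y\|_1\le2^{K_j/2}$, on the
support of $\mu_j$ we have
$|u|\le\sqrt{d_j}\,\|y\|_\infty\le2^{21K_j}$ by \eqref{size}. The term
with $2^k\le|u|<2^{k+1}$ shows that the sum is at least
$(|u|-2^{-21K_j})/4$. Now use Lemma \ref{fresh}.

(b) The conditional means of $\xi_i(\omega)$ and $|\xi_i(\omega)|$ are
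$\zeta_i(\omega)$ and $|\zeta_i(\omega)|$. Initially
$\int|\eta_j(z,g)|\,d\nu\le\alpha_jK_j$. By induction, every coordinate
of $\zeta_i$ and of $\eta_i$ has $L_1(\nu)$-norm at most
$\lambda^{i-j}\alpha_jK_j$. Put $\alpha=\alpha_j(\lambda/200)^{J-j}$.
For $i\ge J$ and $w\in W_i$, this bound and Lemma \ref{flat} give
\begin{gather}
\int\Pi^i_{k,\omega}\,d\nu\le\alpha2^k/|I_i|,\label{intens}\\
\int|\langle w,\zeta_i\rangle|\,d\nu\le\alpha K_i\|U_{i-1}^*w\|_1
\le\alpha K_i^{-1}\bigl(\|w\|_1+2^{-K_i}\|w\|_2\bigr).\label{drift}
\end{gather}
We estimate the terms on the right of \eqref{pair}. First,
\[ \langle f_i,\xi_i\rangle=\sum_{k,\omega}\sgn\zeta_i(\omega)\,
2^{-k}f_i(\omega)\,\Pi^i_{k,\omega}.\]
By \eqref{intens} and \eqref{dyadic}, the terms with
$2^k<|f_i(\omega)|$ vanish outside a set of measure at most
$2\alpha\|f_i\|_1$. By the same estimates, the sum of the other terms,
less its conditional mean, has squared $L_2(\nu)$-norm at most
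$2\alpha\|f_i\|_1$. That conditional mean is
\[ \frac1{K_i}\sum_{K_i<k\le2K_i}
\langle f_i1_{\{|f_i|\le2^k\}},\zeta_i\rangle .\]
Each truncation here has $L_2$-norm at most $2^{K_i}\sqrt c$. By
\eqref{drift}, the conditional mean has $L_1(\nu)$-norm at most
$2\alpha K_i^{-1}\sqrt c$.

Next, \eqref{comm} gives
\[ \langle h_i,\xi_i-A_{i-1}\xi_{i-1}\rangle=
\langle h_i,\xi_i-\zeta_i\rangle+\langle h_i-Q_ih_i,\zeta_i\rangle .\]
The first summand has conditional mean zero. By \eqref{intens}, its
squared $L_2(\nu)$-norm is at most
$\alpha2^{-K_i}\|h_i\|_2^2\le\alpha|h_i|_i^2$. By \eqref{drift}, the
second has $L_1(\nu)$-norm at most
$\alpha K_i^{-1}i^4|h_i|_i\le\alpha|h_i|_i$.

Conditionally centred terms with different $i$ are orthogonal. Adding
up, we can write \eqref{pair} as $Y_0+Y_1+Y_2$, where
\[ \nu(Y_0\ne0)\le2\alpha c,\qquad\int|Y_1|\,d\nu\le2\alpha\sqrt c,\qquad
\int Y_2^2\,d\nu\le4\alpha c .\]
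Hence $\psi_j(x)\le2\alpha c+4\alpha\sqrt c+8\alpha c\le14\alpha\sqrt c$.
\end{proof}

\begin{theorem}\label{positive}
The Banach space $E_\lambda^*$ is unitarily representable. If
$\lambda<200$, so is $\widehat{E_\lambda}$.
\end{theorem}
\begin{proof}
Let $x\in X_0$ have a decomposition of cost $c\le1$, and put
$y_j=f_j+h_j$. For a given $j$ write $x=x'+x''$, where $x'$ comes from
the pairs of index at most $j$ and $x''$ from the others. Then $x'_j=y_j$
and $x'_i=0$ for $i>j$, so $\psi_j(x')=\psi_j(y_j)$. Also
$\psi_j(x'')\le14\alpha_j\sqrt c$. Therefore
\[ \tfrac1{160}[y_j]_j-2^{-K_j}-14\alpha_j\le\psi_j(x)\le
16[y_j]_j+28\alpha_j\sqrt c .\]
Let $\psi=\sum_j\psi_j$, and take $j_0$ so large that
$\sum_j(2^{-K_j}+14\alpha_j)<10^{-4}$. If $\|x\|=1/2$, Lemma \ref{dual}
provides a decomposition with $c\le1$, and shows that
$\sum_j[y_j]_j\ge1/4$. Using also monotonicity along rays, we obtain
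\begin{equation}\label{psi}
\psi(x)\le17\|x\|^{1/2}\ \text{ if }\|x\|<1,\qquad
\psi(x)\ge10^{-3}\ \text{ if }\|x\|\ge1/2 .
\end{equation}
Since each $\sqrt{\psi_j}$ is subadditive, the map
$x\mapsto(\sqrt{\psi_j(x)})_j$ from $X_0$ to $\ell_2$ is uniformly
continuous. So the $\psi_j$ and their sum extend to continuous negative
definite functions on $E_\lambda^*$, and \eqref{psi} persists. The
dilates of $e^{-1000\psi}$ satisfy Lemma \ref{pd}. This proves the first
assertion.

Now let $\lambda<200$. We claim that each $\psi_j$ is
$\tau_k$-continuous. Since $E_\lambda$ is separable and $\sqrt{\psi_j}$
is subadditive, it is enough to show that every weak$^*$-null sequence
$(x^n)$ with $\|x^n\|\le1/2$ has a subsequence along which $\psi_j$
tends to $0$. Lift the $x^n$ to elements of $\mathcal L$ of cost at most
$1/2$, and pass to a coordinatewise convergent subsequence. Its limit
lifts $0$. Subtracting the limit, we get liftings of cost at most $1$
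that tend to $0$ coordinatewise. For fixed $J>j$, the part of these
liftings with indices below $J$ tends to $0$ in norm. Lemma
\ref{chain}(b) applies to the remaining part by continuity. Hence
$\limsup_n\psi_j(x^n)\le14\alpha_j(\lambda/200)^{J-j}$ for every $J>j$,
and the claim follows.

The functions $2000\sum_{j\le J}\psi_j$ are thus $\tau_k$-continuous,
and they increase to $2000\psi$. By \eqref{psi} and compactness, they
satisfy the third condition of Theorem \ref{char}.
\end{proof}

\section{On the threshold for unitary representability}\label{s5}
We turn to the negative results. Let $\mathcal Y_j\subset W_j$ be the
finite set of vectors
\[ y=2^{-k}\sum_{i\le2^k}\pm\delta_{\omega_i},\qquad
1\le k\le K_j,\quad\omega_1,\dots,\omega_{2^k}\in I_j\text{ distinct}.\]
Such a vector has $\|y\|_1=1$, and its support has measure at most
$2^{-K_j}$ by \eqref{size}. If $y=f+h$, integration over that support
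gives $1\le\|f\|_1+2^{-K_j/2}\|h\|_2$. By Lemma \ref{dual}(b),
\begin{equation}\label{test}
1\le\|y\|\le j^2\qquad(y\in\mathcal Y_j).
\end{equation}

Let $\Pb$ be a probability. A linear map
$T\colon E_\lambda^*\to L_0(\Pb)$ determines random vectors
$\xi_j\in W_j$ through $Ty=\langle y,\xi_j\rangle$, $y\in W_j$. We
associate with it the random quantities
\[ \xi_j^\sharp(z)=\frac1{d_j}\max_b|\xi_j(z,b)|,\qquad
\rho_j=\int_{\Omega_j}\xi_j^\sharp .\]

\begin{lemma}\label{trace}
Suppose that $\Pb(|Tx|>u)\le C\|x\|/u$ for all $x$ and all $u>0$, and
that $\lambda^{-j}\rho_j\to0$ in probability. Then, for $0<p<1$,
\[ \lim_{j\to\infty}\ j\min_{y\in\mathcal Y_j}\|Ty\|_p=0 .\]
\end{lemma}
\begin{proof}
We first compare $\rho_j$ with $\rho_{j+1}$. For $s\in S_j$,
$a\le d_{j+1}$, $l\le n_j$ and $b\le d_j$, consider the element
\[ h(s',\theta,g,a')=|S_j|\,1_{\{s'=s,\ a'=a\}}\,\varepsilon_l(\theta)\,g_b\]
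of $W_{j+1}$. It satisfies
\[ |\langle h,\xi_{j+1}\rangle|\le
\iint\xi_{j+1}^\sharp(s,\theta,g)\,d\theta\,dg,\qquad
\langle h,A_j\xi_j\rangle=\frac\lambda{m_j}\cdot
\frac{\xi_j(z_{a,l}(s),b)}{d_j}.\]
Let $e_j$ be the maximum of $|\langle h,\xi_{j+1}-A_j\xi_j\rangle|$ over
these $N_j^2m_jd_j$ functions $h$. Then
\[ \rho_{j+1}\ge\frac\lambda{m_j}\int_{S_j}
\max_{a,l}\xi_j^\sharp(z_{a,l}(s))\,ds-e_j .\]
Let $\pi_j(u)$ be the measure of $\{\xi_j^\sharp>u\}$ in $\Omega_j$, and
put
\[ \gamma_j=m_j\pi_j(n_j^2),\qquad
\beta_j=\int_{\Omega_j}\min(\xi_j^\sharp,n_j^2).\]
By pairwise independence and Bonferroni's inequality, the maximum above
exceeds $u$ on a subset of $S_j$ of measure at least
$m_j\pi_j(u)(1-m_j\pi_j(u))$. Integration over $u\ge n_j^2$ yields
\begin{equation}\label{growth}
\rho_{j+1}\ge\lambda(1-\gamma_j)(\rho_j-\beta_j)-e_j .
\end{equation}

We next bound the errors. Since $\|\delta_\omega\|_{(j)}=j^2$, we have
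$\Pb(\xi_j^\sharp(z)>u)\le Cj^2/u$. Hence
\[ \Ex\gamma_j\le Cj^2d_{j+1}/n_j,\qquad\Ex\beta_j\le1+2Cj^2\log n_j .\]
Each $h$ above is fixed by $Q_{j+1}$ and has $\|h\|_2\le N_j$. Also
$\langle h,\xi_{j+1}-A_j\xi_j\rangle=Tx$, where $x=h-A_j^*h$ has norm at
most $|h|_{j+1}\le2^{-100K_j}N_j$. So, by \eqref{size},
\[ \Pb(e_j>1)\le Cm_jd_j\,2^{-40K_j}.\]
Let $H_j$ be the event that $\gamma_i\le2^{-i}$, $\beta_i\le2^i$ and
$e_i\le1$ for all $i\ge j$. These estimates and Markov's inequality give
$\Pb(H_j)\ge1-2^{-j/2}$ for large $j$.

Put $\tau_i=\lambda^{-i}\rho_i$. On $H_j$, \eqref{growth} implies
$\tau_{i+1}\ge(1-2^{-i})\tau_i-2(2/\lambda)^i$ for $i\ge j$. Therefore
\[ \liminf_i\tau_i\ge\tfrac12\tau_j-4(2/\lambda)^j .\]
By hypothesis the left side is almost surely $0$. Thus, almost surely on
$H_j$,
\begin{equation}\label{small}
\|\xi_j\|_1\le d_j\rho_j\le8j^42^j .
\end{equation}

Finally, pick $y\in\mathcal Y_j$ at random, by choosing uniformly first
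$k$, then the points, and then the signs. Fix $\xi_j$. Jensen's
inequality in the signs and \eqref{dyadic} show that the average of
$\min(1,\langle2^jy,\xi_j\rangle^2)$ is at most
\[ \frac1{K_j}\sum_{k=1}^{K_j}2^k\int_{I_j}\min\bigl(1,(2^{j-k}\xi_j)^2\bigr)
\le\frac{4\cdot2^j\|\xi_j\|_1}{K_j}.\]
Under \eqref{small} this is at most $2^{-j/2}$ for large $j$. So some
$y\in\mathcal Y_j$ has $\Pb(|Ty|>2^{-j})\le2^{1-j/2}$. The weak type
estimate and \eqref{test} then give
\[ \|Ty\|_p^p\le2^{-jp}+\frac{(Cj^2)^p}{1-p}\,2^{(1-j/2)(1-p)},\]
which tends to $0$ exponentially.
\end{proof}

\begin{theorem}\label{main}
For $100\le\lambda\le200$, the space $E_\lambda$ is isomorphic to a
subspace of $c_0$ and has the following properties.
\begin{enumerate}
\item The Banach space $E_\lambda^*$ is unitarily representable.
\item The group $\widehat{E_\lambda}$ embeds in no power of $\ell_p$,
$0<p\le2$.
\item The group $\widehat{E_\lambda}$ is unitarily representable if and
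only if $\lambda<200$.
\end{enumerate}
In particular, Corollary \ref{bcap} is false without its approximation
hypothesis.
\end{theorem}
\begin{proof}
By Theorem \ref{positive}, only the negative assertions remain. For each
$y\in\mathcal Y_j$, use \eqref{test} to choose $v_y\in E_\lambda$ with
$\|v_y\|\le2/j$ and $y(v_y)=1/j$. These vectors form a null sequence. So
$q_0(x)=\sup_y|x(v_y)|$ is a continuous seminorm on
$\widehat{E_\lambda}$, and $q_0\ge1/j$ on $\mathcal Y_j$. Consequently,
no map $T$ that satisfies the hypotheses of Lemma \ref{trace} can have
$q_0\le\|T\cdot\|_p$ with $p<1$.

Suppose that $\lambda=200$ and that $\widehat{E_\lambda}$ is unitarily
representable. Take $T$ and $q$ from Lemma \ref{weak} for $q_0$ and
$p=1/2$. We may assume that $q(x)=\sup_{v\in K}|x(v)|$ with $K$ compact.
In particular $q$ is dominated by a multiple of the norm. The numbers
\eqref{normE} tend to $0$ uniformly on $K$. Hence there are positive
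$\sigma_j\to0$ with $q\le\sigma_j\|\cdot\|_{(j)}$ on $W_j$. Now
$R_j\xi_j(z,g)=T(R_j^*\delta_{(z,g)})$ and
$\|R_j^*\delta_{(z,g)}\|_{(j)}=1$, so
\[ \Pb\bigl(|R_j\xi_j(z,g)|>u\bigr)\le\sigma_j/u .\]
Let $L_j=|\Omega_j\times D_j|\le2^{21K_j}$. Outside an event of
probability at most $1/L_j$, all the values of $|R_j\xi_j|$ are at most
$\sigma_jL_j^2$. There
\[ \rho_j\le\|R_j\xi_j\|_1=\int\min\bigl(|R_j\xi_j|,\sigma_jL_j^2\bigr).\]
The expectation of the last integral is at most
$\sigma_j(1+2\log L_j)=o(K_j)$. Since $K_j=\lambda^j$, we get
$\lambda^{-j}\rho_j\to0$ in probability. This contradicts the first
paragraph.

Suppose finally that $\widehat{E_\lambda}$ embeds in a power of
$\ell_p$, for some $\lambda$ and some $0<p\le2$. Then
$q_0\le\|S\cdot\|_p$ for a continuous linear map
$S\colon\widehat{E_\lambda}\to\ell_p$. We may assume $p<1$. Indeed, $S$
is compact on $E_\lambda^*$, so its coordinates can be cut into finite
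blocks whose operator norms are $O(2^{-k})$. If $1\le p\le2$, each
$\ell_p^n$ embeds in $\ell_{1/2}$ with distortion at most $2$, by means
of $p$-stable variables. Embedding the blocks separately gives a
suitable map into $\ell_{1/2}$.

Let $T$ be given by Theorem \ref{density}, so that $\|Tx\|_p=\|Sx\|_p$.
At each atom $n$, the map $x\mapsto Tx(n)$ is a bounded functional. Its
norm bounds $\|R_j\xi_j\|_\infty$, and hence $\rho_j$, for all $j$. So
$\lambda^{-j}\rho_j\to0$ everywhere, and we reach the same
contradiction.
\end{proof}

\begin{remark}
By \cite[Theorem 2.3]{gali}, the Schwartz space $\widehat{E_{200}}$ does
not embed uniformly in any power of $\ell_2$. The Banach space
$E_{200}^*$, on the other hand, embeds uniformly in $\ell_2$.
\end{remark}

\begin{remark}
By Theorem \ref{l1}, any example that separates two of the properties
(A), (B) and (C) has a dual that embeds in $L_0$ but not in $L_1$. This
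is the negative alternative in Kwapie\'n's problem, see
\cite{kwap,kalt}, and it holds for every $E_\lambda^*$. No result on
that problem was used above. The spaces with $\lambda<200$ show that
this feature alone does not prevent $\widehat E$ from being unitarily
representable.
\end{remark}

Two questions are not settled by our results.

\begin{question}
Does Corollary \ref{bcap} hold when $E$ has only the approximation
property?
\end{question}

\begin{question}
By Theorem \ref{l1}, property (A) depends only on the isomorphism class
of $E^*$. Is the same true of (B)?
\end{question}

\end{document}
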